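\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[english]{babel}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ga}{{\mathbb G}_a}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\title[Flat group schemes over a normal base]{Quasi-affineness and quasi-projectivity of flat group schemes over a normal base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Raynaud proved in 1970 that a smooth group scheme with connected fibers over a normal base is quasi-projective locally on the base, and quasi-affine if its generic fiber is affine. We remove the smoothness assumption. Both statements hold for flat separated group schemes of finite type with connected fibers, over a normal noetherian base of any dimension and any characteristic. For quasi-affineness it is enough that the fibers be connected in codimension at most one. We also show that neither connectedness nor normality can be dropped there: in particular, in every characteristic $p>0$ there is a smooth group scheme over a normal crossings threefold which is not quasi-affine although all its fibers are $\Ga^2$. The main tool, developed in the first part, is an integrality theorem for the norm of a function along a complete intersection multisection.
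\end{abstract}
\maketitle

\textbf{Mathematics Subject Classification. Primary: 14L15. Secondary: 14C20, 14L30.}\\\indent
\textbf{Key words:} flat group schemes, quasi-affine morphisms, ample sheaves, torsors.

\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
Let $S$ be a noetherian scheme and $G$ a flat and separated $S$-group scheme of finite type. Two basic questions about $G$ are whether it is quasi-projective, at least locally on $S$, and whether it is quasi-affine when its fibers are affine. The following answers are classical. Over a field quasi-projectivity goes back to Chow (\cite{Chow}). Over a Dedekind scheme $G$ is affine as soon as its generic fiber is, by a theorem of Raynaud and Anantharaman (\cite{Ana}, Proposition 2.3.1; see also \cite{PY}, Proposition 3.1). Over a normal base of any dimension Raynaud treated \emph{smooth} group schemes with connected fibers: they are quasi-projective locally on $S$ (\cite{Ray}, V and VI), and quasi-affine if the generic fibers are affine (\cite{Ray}, VII, 2.2). He also showed that such a group need not be affine, even over a regular surface (\cite{Ray}, VII, \S 3), a phenomenon which has reappeared in Bruhat--Tits theory over bases of higher dimension (\cite{BP}), and that normality is needed for quasi-projectivity (\cite{Ray}, XII). To our knowledge two problems have remained open. Can smoothness be replaced by flatness when $\dim S\geq 2$? Is normality needed for quasi-affineness?

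In this paper we answer both. Over a normal base a flat separated group scheme of finite type is quasi-affine if its generic fiber is affine and its fibers are connected in codimension $\leq 1$ (Theorem \ref{thmA}); hence all its torsors are schemes. It is quasi-projective locally on the base if all its fibers are connected (Theorem \ref{thmB}). On the other hand quasi-affineness fails, already for smooth commutative groups, if either the normality of the base or the connectedness of the fibers is dropped (Theorem \ref{thmC}). We do not decide whether the ample sheaf of Theorem \ref{thmB} can be chosen globally on $S$.

Raynaud's method, which goes back to Weil, is to move the complement of an affine open subset by means of the theorem of the square. We keep this plan. Smoothness is used in it to know that this complement is a Cartier divisor, and that a rational function on $G$ becomes a unit along a vertical divisor after division by a constant. A flat group scheme need not be normal, and its normalization need not be a group, so these two facts are no longer available. We replace a function $f$ on the generic fiber by the norm $g\mapsto\prod_{z\in Z}f(zg)$, where $Z\subset G$ is finite and flat over $S$ and is a complete intersection in $G$. Since complete intersections lift, the family of translates $Zg$ extends from the singular parameter space $G$ to a formally smooth one, and there Gauss's lemma applies. This is done in \S\ref{secNorm}. Norms of translates under a finite \emph{subgroup} are a standard tool for quotients (\cite{SGA3}, V), and the role of complete intersections recalls the theory of incidence divisors (\cite{BK}). The two positive results are proved in \S\ref{secAmple} and the counterexamples are given in \S\ref{secCounter}.

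\subsection{Notations and conventions}
Except in \S\ref{secCounter}, $S$ is an integral, normal, noetherian scheme with function field $K$, and $G$ is a flat and separated $S$-group scheme of finite type, with unit section $e$. The fibers of $G$ are Cohen--Macaulay (\cite{SGA3}, VI$_{\rm A}$, 1.1.1) and they all have the same pure dimension, denoted by $d$. A connected fiber is geometrically irreducible (\cite{SGA3}, VI$_{\rm A}$, 2.4). When $S=\Spec A$ is local, $s$ is its closed point and $e_s$ the unit point of $G_s$; an open subset containing $e_s$ then contains $e(S)$.

A \emph{vertical point} of $G$ is a generic point of a fiber $G_\xi$, where $\xi\in S$ has codimension one. By flatness a point of codimension $\leq1$ of $G$ is vertical or belongs to $G_K$. Again by flatness $\cO_{G,x}\subset \cO_{G,x}\otimes K$ for every $x\in G$. We say that an element of the second ring is \emph{regular at $x$} (resp.\ \emph{a unit at $x$}) if it belongs to $\cO_{G,x}$ (resp.\ to $\cO_{G,x}^\times$). Both properties can be checked in any faithfully flat $\cO_{G,x}$-algebra $B$, because $bB\cap\cO_{G,x}=b\,\cO_{G,x}$ for all $b\in\cO_{G,x}$.

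\section{A norm construction}\label{secNorm}

In this section $S=\Spec A$ is affine.

\begin{definition}
A \emph{multisection} of $G$ is a nonempty, finite and flat $S$-scheme $T$ together with an $S$-morphism $T\to G$. We write $T\subset U$ if this morphism factors through the open subset $U$. We denote by $T^{\pm}$ the multisection $T\sqcup T$, mapped to $G$ by $t$ on the first copy and by $t^{-1}$ on the second. Multisections of this form are called \emph{symmetric}.

A \emph{slice} is a nonempty closed subscheme of $G$, finite and flat over $S$, which is locally defined by $d$ equations. A multisection is \emph{regular} if it is a finite coproduct of slices.
\end{definition}

These notions are stable under base change, and $T^\pm$ is regular if $T$ is.

\begin{notation}
Let $T$ be a multisection. The projection $pr:T\times_SG\to G$ and the morphism $\mu:T\times_SG\to G$, $(t,g)\mapsto tg$, are finite and flat. For an open subset $U\subset G$ we consider the open subset
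$$T*U:=G\smallsetminus pr\bigl(\mu^{-1}(G\smallsetminus U)\bigr)=\{g\mid Tg\subset U\}.$$
If $f$ is a function on an open subset of $G_K$ and $E$ is a Cartier divisor on $G_K$, we denote by $T*f$ and $T*E$ the norms along $pr$ of $\mu^*f$ and $\mu^*E$ (\cite{EGA}, IV, 21.5). Using $gt$ instead of $tg$ we define $U*T$, $f*T$ and $E*T$.
\end{notation}

The left and the right operations commute with each other, with base change and with $f\mapsto\dv f$. If $f\in\cO(G_K)$ is invertible exactly on $U_K$, then $T*f$ is invertible exactly on $(T*U)_K$. Likewise, if $E$ is effective with support $G_K\smallsetminus U_K$, then $T*E$ is effective with support $G_K\smallsetminus(T*U)_K$. For two multisections $Z,T$ we have
\begin{equation}\label{eqSwap}
T\subset Z*U\iff Z\subset U*T,
\end{equation}
since both conditions mean that the multiplication $Z\times_ST\to G$ lands in $U$. Any statement on the left operations holds for the right ones, by passing to the opposite group.

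\begin{lemma}\label{lemAffine}
If $U$ is affine then $T*U$ is affine.
\end{lemma}
\begin{proof}
Let $A'\subset\overline K$ be the $A$-algebra generated by the images of the finitely many $A$-homomorphisms $\cO(T)\to\overline K$. It is finite over $A$, and these homomorphisms define sections $t_1,\dots,t_n$ of $T_{A'}$. They cover the generic fiber of $T_{A'}$, which is dense by flatness, so they cover $T_{A'}$. Hence $(T*U)_{A'}=\bigcap_it_i^{-1}U_{A'}$, which is affine because $G$ is separated. We conclude by Chevalley's theorem on finite surjective morphisms (\cite{EGA}, II, 6.7.1).
\end{proof}

\begin{lemma}\label{lemSlice}
Let $R$ be a noetherian henselian local $A$-algebra and $z$ a closed point of the closed fiber of $G_R$. Let $h_1,\dots,h_d\in\cO_{G_R,z}$ restrict to a system of parameters of this fiber at $z$. Then $\cO_{G_R,z}/(h_1,\dots,h_d)$ is finite and flat over $R$. In particular, if $A$ is henselian local, every closed point of $G_s$ is the closed point of a local slice.
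\end{lemma}
\begin{proof}
The fiber is Cohen--Macaulay, so the $h_i$ restrict to a regular sequence on it. Their zero scheme, defined in a neighborhood of $z$, is therefore flat at $z$ (\cite{EGA}, IV, 11.3.8). It is also quasi-finite at $z$. As $R$ is henselian, its local scheme at $z$ is open in it and finite over $R$ (\cite{EGA}, IV, 18.5.11). This local scheme is then closed in the separated $R$-scheme $G_R$.
\end{proof}

\begin{lemma}\label{lemGauss}
Let $P=A[[y_1,\dots,y_n]]$ and let $N$ be a unit of $P\otimes_AK$. Then $N/N(0)$ is a unit of $P$.
\end{lemma}
\begin{proof}
We may assume $N(0)=1$. Let $v$ be the valuation attached to a prime of height one of $A$. The coefficients of an element of $P\otimes_AK$ have a common denominator, so we can extend $v$ to $P\otimes_AK$ by taking the minimum over the coefficients. This extension is additive on products, because power series over the residue field of $v$ form a domain. The constant terms show that $v(N)\leq0$ and $v(N^{-1})\leq0$, and the sum of these two integers is zero. So $v(N)=0$ for every $v$. As $A$ is normal, all the coefficients of $N$ lie in $A$.
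\end{proof}

\begin{theorem}\label{thmNorm}
Assume that $A$ is henselian local. Let $V\subset G$ be open, $Z\subset V$ a regular multisection and $f\in\cO(V_K)^\times$. Let $F$ be $Z*f$ or $f*Z$. Then $F/F(e)$ is a unit at $e_s$.
\end{theorem}

Here $F(e)\in K^\times$ is the value at the unit point of $G_K$. The statement makes sense because $e_s$ belongs to $Z*V$ and to $V*Z$.

\begin{proof}
We treat $F=Z*f$. The norm is multiplicative on disjoint unions and $A$ is henselian, so we may assume that $Z$ is a local slice. Let $z$ be its closed point.

Let $I\subset\cO_{G,e_s}$ be the ideal of the unit section and $B$ the $I$-adic completion of $\cO_{G,e_s}$. It is faithfully flat over $\cO_{G,e_s}$, and $B/IB=A$. Generators of $I$ give a surjection
$$P:=A[[y_1,\dots,y_n]]\longrightarrow B .$$
The ring $P$ is noetherian and local. It is henselian, since it is $(y)$-adically complete and $P/(y)=A$ is henselian. The closed fibers of $G_P$ and $G_B$ are both $G_s$.

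Let $g\in G(B)$ be the tautological point. The translate $Z_B\,g$ is a closed subscheme of $G_B$, locally defined by $d$ equations and finite over $B$. Its closed fiber is $Z_s$, because $g$ reduces to $e_s$. It is thus the spectrum of the quotient of $\cO_{G_B,z}$ by $d$ elements. We lift these elements to $H_1,\dots,H_d\in\cO_{G_P,z}$ and we set
$$\widetilde Z:=\Spec\cO_{G_P,z}/(H_1,\dots,H_d).$$
On $G_s$ the $H_i$ define $Z_s$, so $\widetilde Z$ is finite and flat over $P$ by Lemma \ref{lemSlice}. By construction $\widetilde Z\otimes_PB=Z_B\,g$.

The projection $\widetilde Z\to G$ factors through $V$, since $\widetilde Z$ is local and $z\in V$. Therefore $f$ pulls back to a unit on $\widetilde Z\otimes_AK$, and its norm $N$ is a unit of $P\otimes_AK$. Norms commute with base change, so the image of $N$ in $B\otimes_AK$ is the norm of $f$ on $(Z_B\,g)\otimes_AK$, that is, the image of $F$. Reducing modulo $I$ we get $N(0)=F(e)$. By Lemma \ref{lemGauss} the image of $F/F(e)$ is a unit of $B$, and we conclude by faithful flatness.
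\end{proof}

\begin{remark}
The conclusion may fail for $f$ itself. Let $A=k[[t]]$ with $\operatorname{char}k=p>0$ and let $G\subset\Ga^2$ be defined by $x^p-t^{p-1}x=t^{p+1}y$. Its fibers are connected. Its normalization is $w^p-w=ty$, where $w=x/t$, and has $p$ components over the special fiber of $G$. For $\lambda\in k\smallsetminus\mathbb F_p$ the zero of $f=w-\lambda$ is a closed point of $G$ lying in $G_K$. The function $f$ takes distinct nonzero values on the $p$ components, so $f/f(e)$ is not regular at $e_s$. For the slice $Z=\{y=0\}$ one finds $Z*f=ty-(\lambda^p-\lambda)$.
\end{remark}

\section{Existence of an ample sheaf}\label{secAmple}

\subsection{Divisors and translations}
We collect what we need about divisors on $G$ and on $G_K$.

\begin{lemma}\label{lemHartogs}
Let $V\subset G$ be open. A function on $V_K$ which is regular at the vertical points of $V$ extends to $V$. An invertible function on $V_K$ which is a unit at these points extends to an invertible function on $V$.
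\end{lemma}
\begin{proof}
The scheme $G$ is flat with Cohen--Macaulay fibers over a normal scheme, so it satisfies $(S_2)$ (\cite{EGA}, IV, 6.4.2). The function is regular outside a closed subset of codimension $\geq2$, hence everywhere (\cite{EGA}, IV, 5.10.5). For the second assertion we apply this also to the inverse.
\end{proof}

\begin{lemma}\label{lemComplement}
Assume that the fibers of $G$ over the points of codimension $\leq1$ are connected. Let $U\subset G$ be an open subset containing $e(S)$. Then $U$ contains all the vertical points. If moreover $U\to G$ is an affine morphism, then $G\smallsetminus U$ is the closure of $G_K\smallsetminus U_K$, and the latter is empty or of pure codimension one. In particular such a $U$ is determined by $U_K$.
\end{lemma}
\begin{proof}
The fibers in question are irreducible and meet $U$, so $U$ contains their generic points. If $U\to G$ is affine, the generic points of $G\smallsetminus U$ have codimension $\leq1$ (\cite{EGA}, IV, 21.12.7). They are thus points of codimension one of $G_K$.
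\end{proof}

The second part applies when $U$ is affine, and also when $U$ is the locus where a section of an invertible sheaf does not vanish.

Let $H$ be a smooth connected group over an algebraically closed field $k$ and $L\in\Pic H$. We use three classical facts. For $a\in H(k)$ the class of $\tau_a^*L\otimes\tau_{a^{-1}}^*L\otimes L^{-2}$ is torsion, $\tau$ denoting left translations (the theorem of the square: \cite{Ray}, IV, 3.3, or \cite{BLR}, \S 6.3). If $H$ is affine then $\Pic H$ is finite (\cite{FI}). An invertible function on $H$ which is $1$ at the origin is a character (\cite{Ros}). They have the following consequences.

\begin{proposition}\label{propField}
Assume that $G_K$ is connected.
\begin{enumerate}
\item Every closed subset of pure codimension one of $G_K$ is the support of an effective Cartier divisor.
\item If $G_K$ is affine then $\Pic G_K$ is torsion.
\item If $E$ is a Cartier divisor on $G_K$ and $T$ is a symmetric multisection, then $T*E-(\deg T)E$ and $E*T-(\deg T)E$ are torsion in $\Pic G_K$.
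\item If $u\in\cO(G_K)^\times$ then a positive power of $u/u(e)$ is a character.
\end{enumerate}
\end{proposition}
\begin{proof}
In characteristic $0$ the group $G_K$ is smooth. In characteristic $p$ its quotient by a high Frobenius kernel is smooth (\cite{SGA3}, VII$_{\rm A}$, 8.3), and the quotient morphism is a finite flat homeomorphism. This gives (1).

Let $H=(G_{\overline K})_{\rm red}$. The kernel of $\Pic G_K\to\Pic G_{\overline K}$ is torsion, as one sees by taking norms from a finite extension of $K$. The kernel of $\Pic G_{\overline K}\to\Pic H$ is zero in characteristic $0$ and is killed by a power of $p$ in characteristic $p$. So (2) and (3) can be checked on $H$, and (2) follows. Write $T=T_0^\pm$, and let $a_i\in H(\overline K)$ be the images of the points of $(T_0)_{\overline K}$, with multiplicities $m_i$. If $L=\cO(E)|_H$, then $\cO(T*E)|_H\simeq\bigotimes_i(\tau_{a_i}^*L\otimes\tau_{a_i^{-1}}^*L)^{m_i}$. This gives (3) on the left, and by symmetry on the right. Finally, if $u(e)=1$, the function $u(xy)u(x)^{-1}u(y)^{-1}$ is $1$ on $H\times H$. So it is $1$ in characteristic $0$, and its $p^j$-th power is $1$ for large $j$ in characteristic $p$.
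\end{proof}

\subsection{Construction of an ample sheaf}
We can now state the main results.

\begin{theorem}\label{thmA}
Let $S$ be an integral, normal, noetherian scheme and $G$ a flat and separated $S$-group scheme of finite type. Assume that the generic fiber of $G$ is affine and that the fibers over the points of codimension $\leq1$ of $S$ are connected. Then $G\to S$ is quasi-affine.
\end{theorem}

\begin{theorem}\label{thmB}
Let $S$ be an integral, normal, noetherian scheme and $G$ a flat and separated $S$-group scheme of finite type with connected fibers. Then every point of $S$ has a Zariski open neighborhood over which $G$ is quasi-projective.
\end{theorem}

The proof of Theorem \ref{thmB} requires two more lemmas. The first moves a slice. The second compares the norms along two multisections, and will be used to descend from the henselization.

\begin{lemma}\label{lemMove}
Assume that $S=\Spec A$ is henselian local and that $G$ has connected fibers. Let $W$ be an open neighborhood of $e_s$. Then the open subsets $W*T$, where $T\subset W$ runs through the symmetric multisections, cover $G$.
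\end{lemma}
\begin{proof}
It is enough to cover a closed point $g$ of an arbitrary fiber $G_{s'}$. Over the finite extension $\kappa(g)$ of $\kappa(s')$, the points $t$ such that $gt\notin W$ or $gt^{-1}\notin W$ form a nowhere dense closed subset. Let $C\subsetneq G_{s'}$ be its image. We need a slice $T_0\subset W\cap W^{-1}$ which does not meet $C$, for then $g\in W*T_0^\pm$.

If $s'=s$ we take a local slice through a closed point of $(W\cap W^{-1})_s\smallsetminus C$.

Assume $s'\neq s$, let $\mathfrak p\subset A$ be the prime of $s'$ and let $\delta=\dim A/\mathfrak p\geq1$. Set $R=\cO_{G,e_s}$, and let $\mathfrak a,\mathfrak b\subset R$ be the ideals of $G_s$ and of the closure of $C$. By flatness $\Spec R/\mathfrak pR$ is irreducible of dimension $\delta+d$, so $\dim R/\mathfrak b\leq\delta+d-1$. By prime avoidance we choose successively $h_1,\dots,h_d$ in the maximal ideal of $R$, with $h_i$ outside the non-maximal minimal primes of $\mathfrak a+(h_1,\dots,h_{i-1})$ and of $\mathfrak b+(h_1,\dots,h_{i-1})$. By Lemma \ref{lemSlice} they define a local slice $T_0$ through $e_s$, and $T_0\subset W\cap W^{-1}$. Its intersection with the closure of $C$ has dimension $\leq\delta-1$. But $T_0$ is finite over $S$, so a point of $T_0$ over $s'$ has a closure of dimension $\delta$. Hence $T_0\cap C=\emptyset$.
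\end{proof}

\begin{lemma}\label{lemCompare}
Assume that $S$ is henselian local and that $G_K$ is connected. Let $U\subset G$ be open, $E$ an effective Cartier divisor on $G_K$ with support $G_K\smallsetminus U_K$, and $Z_1,Z_2\subset U$ two regular multisections. Let $\varphi$ be an invertible meromorphic function on $G_K$ such that
$$\dv\varphi=m\,(Z_1*E-Z_2*E)$$
for some $m\geq1$. Then a positive power of $\varphi/\varphi(e)$ is a unit at $e_s$.
\end{lemma}
\begin{proof}
Let $M$ be the group of meromorphic functions which are invertible on $V_K$ for some open neighborhood $V$ of $e_s$. Let $M_0\subset M$ be the subgroup of those $\psi$ such that a positive power of $\psi/\psi(e)$ is a unit at $e_s$. The quotient $M/M_0$ has no torsion. The function $\varphi$ is invertible on $W_K$, where $W=(Z_1*U)\cap(Z_2*U)$ contains $e_s$. So $\varphi\in M$, and we must prove that $\varphi\in M_0$.

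First, $\cO(G_K)^\times\subset M_0$. Indeed by Proposition \ref{propField} (4) it suffices to treat a character $\chi$. The function $Z_1*\chi$ is a constant multiple of $\chi^{\deg Z_1}$, and it lies in $M_0$ by Theorem \ref{thmNorm}.

Now let $T=T_0^\pm$, where $T_0$ is a local slice through $e_s$, and let $r=\deg T$. Since $T\subset W$, Theorem \ref{thmNorm} gives $\varphi*T\in M_0$. By Proposition \ref{propField} (3) there are $n\geq1$ and $f$ with $\dv f=n(E*T-rE)$. The function $f$ is invertible on the generic fiber of $U\cap(U*T)$, and this open subset contains $Z_1$ and $Z_2$ by \eqref{eqSwap}. So $Z_1*f$ and $Z_2*f$ lie in $M_0$, again by Theorem \ref{thmNorm}. As left and right operations commute, the two functions
$$\Bigl(\frac{\varphi*T}{\varphi^{\,r}}\Bigr)^{n}\qquad\text{and}\qquad\Bigl(\frac{Z_1*f}{Z_2*f}\Bigr)^{m}$$
have the same Cartier divisor on $G_K$. Their quotient is thus in $\cO(G_K)^\times\subset M_0$. It follows that $\varphi^{rn}\in M_0$, whence $\varphi\in M_0$.
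\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Quasi-affineness is local on $S$, spreads out from a local ring to a neighborhood, and descends along faithfully flat quasi-compact morphisms (\cite{EGA}, IV, 8.10.5 and 2.7.1). The hypotheses are preserved by passing to the henselization of a local ring of $S$. So we assume that $S=\Spec A$ is henselian local.

Let $U$ be an affine open neighborhood of $e_s$ and $Z$ a local slice through $e_s$. Then $Z\subset U$, and $W=Z*U$ is an affine neighborhood of $e_s$ by Lemma \ref{lemAffine}. By Lemma \ref{lemComplement} and Proposition \ref{propField} (1), (2), there is $f\in\cO(G_K)$ which is invertible exactly on $U_K$. The function
$$F=\frac{Z*f}{(Z*f)(e)}\in\cO(G_K)$$
is invertible exactly on $W_K$. By Theorem \ref{thmNorm} it is a unit at $e_s$, hence at every vertical point (Lemma \ref{lemComplement}). By Lemma \ref{lemHartogs} we have $F\in\cO(G)$. Its non-vanishing locus $G_F$ contains $e(S)$ and has generic fiber $W_K$. So $G_F=W$ by Lemma \ref{lemComplement}, and $G_F$ is affine.

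Let $\rho:G\to Y=\Spec\cO(G)$ be the canonical morphism. Let $Y_0$ be the largest open subset of $Y$ over which $\rho$ is an isomorphism, and $\Omega=\rho^{-1}(Y_0)$. Since $G_F$ is affine with ring $\cO(G)_F$, we have $e(S)\subset G_F\subset\Omega$. It remains to show that $\Omega=G$.

Let $S'$ be any affine open subset of $G$, viewed as a flat $S$-scheme of finite type. By flatness $Y_{S'}=\Spec\cO(G_{S'})$. The morphism $Y_{S'}\to Y$ is flat and of finite presentation, hence open. By descent of isomorphisms, the largest open subset of $Y_{S'}$ over which $\rho_{S'}$ is an isomorphism is therefore $(Y_0)_{S'}$. Consequently $\Omega_{S'}$ is stable under every automorphism of the scheme $G_{S'}$. It contains the unit section, so by translation it contains the section given by the inclusion $S'\subset G$. This means that $S'\subset\Omega$. Hence $\rho$ is an open immersion.
\end{proof}

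\begin{proof}[Proof of Theorem \ref{thmB}]
By \cite{EGA}, IV, 8.10.5, we may assume that $S=\Spec A$ is local. We fix an affine open neighborhood $U$ of $e_s$ and an effective Cartier divisor $E$ on $G_K$ with support $G_K\smallsetminus U_K$ (Lemma \ref{lemComplement} and Proposition \ref{propField} (1)).

\emph{The henselian case.} Assume that $A$ is henselian. Let $Z=Z_0^\pm\subset U$, where $Z_0$ is a local slice through $e_s$, and set $W=Z*U$ and $\Delta=Z*E$. We construct an ample effective Cartier divisor $D$ on $G$, disjoint from $e(S)$, such that $D_K=m\Delta$ for some $m\geq1$.

By Lemma \ref{lemMove} there are finitely many symmetric multisections $T_j\subset W$, of degrees $r_j$, such that the open subsets $W_j=W*T_j$ cover $G$. Each $W_j$ contains $e_s$ and is affine by Lemma \ref{lemAffine}. By Proposition \ref{propField} (3) there are $n_j\geq1$ and $f_j$ with $\dv f_j=n_j(E*T_j-r_jE)$. Taking powers we can arrange that $m=n_jr_j$ does not depend on $j$. The function $f_j$ is invertible on the generic fiber of $U\cap(U*T_j)$, an open subset which contains $Z$ by \eqref{eqSwap}. By Theorem \ref{thmNorm} a constant multiple $F_j$ of $Z*f_j$ is a unit at $e_s$, hence at all the vertical points. On $G_K$ we have
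$$\dv F_j=n_j\,(\Delta*T_j)-m\Delta,$$
and $\Delta*T_j$ is effective with support $G_K\smallsetminus(W_j)_K$. By Lemma \ref{lemHartogs} the functions $1/F_j$ and $F_i/F_j$ are regular on $W_j$, and $F_i/F_j$ is invertible on $W_i\cap W_j$. So the local equations $1/F_j$ define an effective Cartier divisor $D$, which misses $e(S)$ and satisfies $D_K=m\Delta$. Each $F_i$ is a global section of $\cO(D)$. The non-vanishing locus of this section contains $W_i$ and has the same generic fiber, so it is $W_i$ by Lemma \ref{lemComplement}. These loci are affine and cover $G$, hence $\cO(D)$ is ample (\cite{EGA}, II, 4.5.2).

\emph{The general case.} We apply the above over the henselization of $A$ and spread out (\cite{EGA}, IV, \S 8). We obtain a surjective \'etale morphism $S'\to S$, with $S'$ affine and integral with function field $K'$, together with the following data: a regular symmetric multisection $Z\subset U_{S'}$, and an ample effective Cartier divisor $D$ on $G_{S'}$, disjoint from the unit section, with $D_{K'}=m\,(Z*E)$. By Proposition \ref{propField} (3), after replacing $D$ and $m$ by a multiple, there is a meromorphic function $\psi$ on $G_{K'}$ such that
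$$\dv\psi=D_{K'}-m(\deg Z)E,\qquad\psi(e)=1.$$
The scheme $S''=S'\times_SS'$ is a finite disjoint union of integral normal schemes. Let $Z_i,D_i,\psi_i$ be the pullbacks of $Z,D,\psi$ by its two projections, and $\varphi=\psi_1/\psi_2$. On the generic fibers of $G_{S''}$ we have $\dv\varphi=m(Z_1*E-Z_2*E)$ and $\varphi(e)=1$.

Let $\xi\in S''$ have codimension one. Lemma \ref{lemCompare}, applied over the henselization of $\cO_{S'',\xi}$, shows by faithful flatness that a positive power of $\varphi$ is a unit at $e_\xi$, hence at the vertical point over $\xi$. Moreover $\varphi$ is invertible on $G_{S''}\smallsetminus(D_1\cup D_2)$ over a dense open subset of $S''$, and $D_1\cup D_2$ contains no vertical point. So $\varphi$ itself is a unit at all but finitely many vertical points, and a single power $\varphi^N$ is a unit at all of them. By Lemma \ref{lemHartogs} the equality $\dv\varphi^N=ND_1-ND_2$ then holds on the whole of $G_{S''}$.

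Thus $\varphi^N$ defines an isomorphism $\cO(ND_1)\simeq\cO(ND_2)$. It satisfies the cocycle condition on the generic fibers, because $\varphi=\psi_1/\psi_2$, hence everywhere by flatness. So $\cO(ND)$ descends to an invertible sheaf on $G$, which is ample by \cite{EGA}, IV, 2.7.2.
\end{proof}

\begin{corollary}
Let $G\to S$ be as in Theorem \ref{thmA} and let $X$ be any $S$-scheme. Every fppf sheaf on $X$ which is a torsor under $G_X$ is represented by a quasi-affine $X$-scheme. In particular the classifying stack of $G$ has quasi-affine diagonal.
\end{corollary}
\begin{proof}
A torsor, as well as the sheaf of isomorphisms between two torsors, is locally isomorphic to $G_X$. Descent is effective for quasi-affine morphisms (\cite{SGA1}, VIII, 7.9).
\end{proof}

\section{Two counterexamples}\label{secCounter}

In this section $k$ is any field of characteristic $p>0$ and $A=k[s,t]$ is a polynomial ring.

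\begin{theorem}\label{thmC}
There are smooth, separated, commutative group schemes of finite type which are not quasi-affine over their base, of each of the following two kinds:
\begin{enumerate}
\item over the affine plane $\Spec A$, with fibers isomorphic to $\Ga$ or to $\Ga\times\mathbb Z/p$;
\item over $\Spec A[r_1,r_2]/(r_1r_2)$, with all fibers isomorphic to $\Ga^2$.
\end{enumerate}
\end{theorem}

Both constructions rest on one computation.

\begin{lemma}\label{lemPoly}
Let $n\geq1$ and $c=s/t^n$. If $Q(X)$ and $Q(X+c)$ both belong to $A[X]$, then $Q\in A[t^nX,\,t^nX^2-sX]$.
\end{lemma}
\begin{proof}
Set $z=t^nX$, $y=t^nX^2-sX$, $R=A[z,y]$ and $X'=X-c$. We have $z=t^nX'+s$ and $y=t^nX'^2+sX'$, so $R\subset A[X]\cap A[X']$. Since $z^2=sz+t^ny$, every element of $R$ has the form $\alpha(y)+z\beta(y)$, with $\alpha,\beta$ polynomials over $A$. Its images in $A[X]/(t)$ and in $A[X']/(t)$ are $\alpha(-sX)$ and $\alpha(sX')+s\beta(sX')$. If both vanish then $t$ divides $\alpha$ and $\beta$, so the element lies in $tR$.

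By hypothesis $Q\in A[X]\cap A[X']$, and $t^jQ\in R$ for large $j$. If $j\geq1$ both images of $t^jQ$ vanish, so $t^{j-1}Q\in R$. By descending induction $Q\in R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
(1) Over $A[1/s]$ let $G'\subset\Ga^2$ be the smooth subgroup scheme defined by $z^p-s^{p-1}z=ty$. The homomorphism
$$\mathbb G_{a,A[1/s]}\longrightarrow G',\qquad x\longmapsto(z,y)=(tx,\ t^{p-1}x^p-s^{p-1}x)$$
is an isomorphism onto the open subset where $t$ or $z^{p-1}-s^{p-1}$ is invertible. Its inverse is $x=z/t=y/(z^{p-1}-s^{p-1})$. Let $G$ be obtained by gluing $G'$ and $\mathbb G_{a,A}$ along $\mathbb G_{a,A[1/s]}$. The squares of the two charts cover $G\times_AG$, so the group laws glue. The unit section is closed in both charts, so $G$ is separated. It is smooth and its fibers are as stated.

Let $Q\in A[x]$ be the restriction to $\mathbb G_{a,A}$ of a function on $G$. The section $(z,y)=(s,0)$ of $G'$ is given by $x=s/t$ where $t\neq0$. Translating by it we find $Q(x+s/t)\in A[1/s][x]\cap A[1/t][x]=A[x]$. By Lemma \ref{lemPoly} the polynomial $Q$ is constant modulo $(s,t)$. So all the functions on $G$ are constant on the fiber $\Ga$ over the origin, and $G$ is not quasi-affine.

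(2) We start from a group of the kind used by Raynaud (\cite{Ray}, VII, \S 3). Over $S_1=\Spec A[r]$ let $\widehat H\subset\Ga^3$ be the smooth subgroup scheme defined by
$$z^p-z=ty+rx_2 .$$
Let $H$ be the open subgroup scheme obtained by removing the closed subset $\{t=r=0,\ z^{p-1}=1\}$. All the fibers of $H$ are isomorphic to $\Ga^2$. The removed subset has codimension two in the regular scheme $\widehat H$, so $\cO(H)=\cO(\widehat H)$. Over $S_0=\{r=0\}=\Spec A$ we identify $H_{S_0}$ with $\Ga^2=\Spec A[x_1,x_2]$ by $z=tx_1$, $y=t^{p-1}x_1^p-x_1$, as in (1). Translation by the section $(z,y,x_2)=(1,0,0)$ of $\widehat H$ preserves $\cO(H)$. Hence the restriction $P\in A[x_1,x_2]$ of any function on $H$ satisfies
\begin{equation}\label{eqHidden}
P(x_1+1/t,\,x_2)\in A[x_1,x_2].
\end{equation}

Let $q=p^2$ and consider the following automorphisms of the group $\Ga^2$ over $A$:
$$\alpha_1(x_1,x_2)=(x_1,\ x_2+sx_1^q),\qquad\alpha_2(x_1,x_2)=(x_1+x_2+sx_1^q,\ x_2+sx_1^q).$$
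The scheme $S=\Spec A[r_1,r_2]/(r_1r_2)$ consists of two copies of $S_1$ glued along $S_0$. We take two copies of $H$, and we identify the closed subscheme $H_{S_0}$ of the $i$-th copy with a fixed $\Ga^2$ by means of $\alpha_i$. Let $G$ be the pushout of these two closed immersions. It is a scheme, it is flat over $S$, and it restricts to the two copies of $H$ (\cite{Fer}, Th\'eor\`emes 5.4 and 2.2). It is of finite type by the Artin--Tate lemma, hence smooth with fibers $\Ga^2$. A flat $S$-scheme is the pushout of its restrictions to the two components of $S$. Applying this to $G\times_SG$ we see that the group laws glue. The unit section is closed in both copies of $H$, so $G$ is separated.

Let $P\in A[x_1,x_2]$ be the restriction of a function on $G$ to the fixed $\Ga^2$. Then $P\circ\alpha_1$ and $P\circ\alpha_2$ satisfy \eqref{eqHidden}. As $\alpha_i$ is a group automorphism over $A$, this says that $P(x+a_i)\in A[x_1,x_2]$, where, with $c=s/t^q$,
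$$a_1=\alpha_1(1/t,0)=(1/t,\ c),\qquad a_2=\alpha_2(1/t,0)=(1/t+c,\ c).$$
So Lemma \ref{lemPoly} applies to $Q(X)=P(X+1/t,\,c)$, with $n=q$. We set $s=0$, which sends $c$ to $0$, and we denote by $\overline P$ the image of $P$. We get
$$\overline P(X+1/t,\,0)\in k[t][t^qX,\ t^qX^2].$$
Now we substitute $X=x_1-1/t$. The elements $t^qX=t^{q-1}(tx_1-1)$ and $t^qX^2=t^{q-2}(tx_1-1)^2$ lie in $t\,k[t,x_1]$, because $q\geq3$. Hence $P(x_1,0)$ is constant modulo $(s,t)$. Thus all the functions on $G$ are constant on the line $x_2=0$ of the fiber over the origin, and $G$ is not quasi-affine.
\end{proof}

\begin{remark}
The group in (2) becomes quasi-affine over the normalization of $S$. So quasi-affineness of a smooth group scheme with connected fibers does not descend along finite surjective morphisms of the base, whereas affineness does by Chevalley's theorem. The group $H$ is not affine, since $\cO(H)=\cO(\widehat H)$; so the conclusion of Theorem \ref{thmA} cannot be improved to affineness.
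\end{remark}

\end{document}
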